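\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath, amsthm, amssymb, fullpage}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\can}{\operatorname{can}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\tr}{\operatorname{tr}}

\theoremstyle{plain}
\newtheorem{mainth}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Entropy and periodic points in non-archimedean H\'enon dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 37P50; Secondary 37F80, 37A35}
\keywords{H\'enon-type polynomial automorphism, Berkovich affine plane,
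entropy, Lyapunov exponent, equidistribution, saddle point}

\begin{abstract}
For every H\'enon-type polynomial automorphism of degree $d>1$ over an
algebraically closed complete non-archimedean field of residue
characteristic $0$, we establish a counterpart of the theorems of Bedford,
Lyubich, and Smillie on the Berkovich affine plane. The periodic points
equidistribute towards the equilibrium measure. The topological entropy is
$0$ if the map or its inverse has an integral normal form, and is $\log d$
otherwise. In the latter case, the equilibrium measure is hyperbolic, is
carried by classical points, and is the unique measure of maximal entropy,
and almost all periodic points are saddles.

We also show that the equilibrium measure is Bernoulli in any residue
characteristic.
\end{abstract}

\maketitle

\section{Introduction}
Let $K$ be an algebraically closed field, complete for a non-trivial
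non-archimedean absolute value, with valuation ring $\cO$ and residue field
$\tilde K$. Let
\begin{gather}
f=h_k\circ\cdots\circ h_1,\qquad h_i(x,y)=(p_i(x)+a_iy,\,x),\label{eq:henon}
\end{gather}
be a {\em H\'enon-type} polynomial automorphism, where $a_i\in K^*$ and
$p_i\in K[x]$ is monic of degree $d_i>1$. It has degree $d:=d_1\cdots d_k$
and Jacobian $J_f:=(-1)^ka_1\cdots a_k$. Up to conjugacy, these are all the
plane polynomial automorphisms of dynamical degree $>1$ (\cite{FM}).

The map $f$ acts on the {\em Berkovich affine plane} $\sA^2$, the space of
multiplicative seminorms on $K[x,y]$ extending $|\cdot|$ (\cite{Ber}). The
points of $K^2\subset\sA^2$ are said to be {\em classical}. The {\em
filled-in Julia set}
\begin{gather*}
\sK(f):=\Bigl\{z\in\sA^2:\sup_{n\in\bZ}\|f^n(z)\|<\infty\Bigr\}
\end{gather*}
is compact, and $h_{\mathrm{top}}(f)$ denotes the topological entropy of $f$
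on it. The norm of a vector or a matrix is the maximum of the absolute values
of its entries, and all measures are Radon. The {\em Green functions} of $f$
are $g^\pm:=\lim_nd^{-n}\log^+\|f^{\pm n}\|$. The {\em equilibrium measure}
of $f$ (see \cite{Iro}) and its {\em Lyapunov exponent} are
\begin{gather*}
\mu_f:=\bigl(\rd\rd^c\max\{g^+,g^-\}\bigr)^{\wedge 2}\quad\text{and}\quad
\chi_f:=\lim_{n\to\infty}\frac1n\int\log\|Df^n\|\,\rd\mu_f.
\end{gather*}
The other exponent is $\log|J_f|-\chi_f$. We also set
\begin{gather*}
\nu_n:=\frac1{d^n}\sum_{z\in K^2:\,f^n(z)=z}\delta_z,
\end{gather*}
where the $d^n$ fixed points of $f^n$ are repeated according to their
multiplicities. Such a point is a {\em saddle} if the eigenvalues of
$Df^n(z)$ satisfy $|\lambda^s(z)|<1<|\lambda^u(z)|$.

Over $\bC$, Smillie \cite{Smi} and Bedford, Lyubich, and Smillie
\cite{BLS1,BLS2} established that {\em the topological entropy of $f$ is
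$\log d$, that $\mu_f$ is Bernoulli and is the unique measure of maximal
entropy, and that the periodic points, almost all of which are saddles,
equidistribute towards $\mu_f$.}

Over $K$, the one-dimensional theory is due to Favre and Rivera-Letelier
\cite{FRL10,FRL25}. In particular, a polynomial of degree $d$ in residue
characteristic $0$ either has potentially good reduction and entropy $0$, or
has a positive Lyapunov exponent and entropy $\log d$. Much less has been
known in dimension two. Allen, DeMark, and Petsche \cite{ADP} found the
horseshoes among the quadratic H\'enon maps. Favre, Truong, and Xie
\cite{FTX} bounded the entropy of any rational map by its dynamical degrees,
and showed that it vanishes for maps extending to a projective model over
$\cO$. Irokawa \cite{Iro} obtained $\mu_f$ as the limit of the measures of a
degenerating complex family. Arithmetic equidistribution applies to the
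periodic points when $f$ is defined over a global field (see Lee \cite{Lee}
for number fields), but says nothing about entropy or multipliers. The lack
of a non-archimedean theory for plane automorphisms was recently pointed out
by Cantat and Dujardin \cite[\S1.5]{CD}.

The problem addressed here is to determine the entropy of $f$, and to decide
for which $f$ the above theorems hold over $K$. We solve it completely in
residue characteristic $0$, which is the case arising from degenerations of
complex maps.

\subsection{Over an arbitrary non-archimedean field}
Let $\Omega$ be the space of all connected components of $\sK(f)$. We begin
by describing $\mu_f$ in terms of $\Omega$.

\begin{mainth}\label{th:structure}
Every component $\omega\in\Omega$ contains a unique point $\xi(\omega)$ at
which $|Q|$ attains its maximum on $\omega$ for all $Q\in K[x,y]$. Letting
$\mm$ be the image of $\mu_f$ in $\Omega$, we have
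\begin{gather}
\mu_f=\int_\Omega\delta_{\xi(\omega)}\,\rd\mm(\omega),\label{eq:disintegration}
\end{gather}
and $(f,\mu_f)$ is isomorphic to a $($possibly trivial$)$ Bernoulli shift.
Every $f$-invariant probability measure $\nu$ on $\sK(f)$ satisfies
$h_\nu(f)\le\log d$, and if the equality holds, then the image of $\nu$ in
$\Omega$ is $\mm$.
\end{mainth}

Since $\sK(f)$ need not be metrizable, an isomorphism means one of measure
algebras. The bound $\log d$ itself is known from \cite{FTX}; what we need is
the case of equality.

\subsection{The entropy in residue characteristic $0$}
In the next two theorems, we assume that
\begin{gather}
\operatorname{char}\tilde K=0,\quad|J_f|\le1,\quad
\text{and each $p_i$ has no term of degree $d_i-1$}.\label{eq:standing}
\end{gather}
The last two conditions are achieved by conjugating $f$ or $f^{-1}$. We say
$f$ is {\em integral} if $a_i\in\cO$ and $p_i\in\cO[x]$ for every $i$. The
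$a_i$ need not be units, so this is weaker than good reduction.

\begin{mainth}\label{th:entropy}
Assume \eqref{eq:standing}.
\begin{enumerate}
\item If $f$ is integral, then $h_{\mathrm{top}}(f)=\chi_f=0$, $\mu_f$ is the
Dirac measure at a non-classical point, and $f$ has no saddles.
\item If $f$ is not integral, then $h_{\mathrm{top}}(f)=\log d$, $\chi_f>0$,
and $\mu_f$ is the unique measure of maximal entropy. Moreover, $\mm$-almost
every component of $\sK(f)$ is a single classical point, so $\mu_f(K^2)=1$.
\end{enumerate}
\end{mainth}

In (2), $f$ need not be a horseshoe. For example, if $|c|>1$, then
$(x^3+cx^2+y,x)$ has a non-integral normal form, but its filled-in Julia set
contains the bidisk of radius $1/|c|$.

\subsection{The periodic points in residue characteristic $0$}
The last result concerns the distribution of the periodic points and of their
multipliers.

\begin{mainth}\label{th:periodic}
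Assume \eqref{eq:standing}. Then
\begin{gather}
\lim_{n\to\infty}\nu_n=\mu_f\quad\text{weakly on }\sA^2.\label{eq:equidist}
\end{gather}
If $f$ is not integral, then for every $\epsilon>0$, all but $o(d^n)$ of the
fixed points $z$ of $f^n$, counted with multiplicities, are saddles
satisfying $|n^{-1}\log|\lambda^u(z)|-\chi_f|<\epsilon$.
\end{mainth}

For instance, let $(f_t)$ be a complex family in the above normal form, whose
coefficients are meromorphic at $t=0$ and whose Jacobian is bounded there.
Take as $K$ the completed field of Puiseux series, with $|t|=e^{-1}$. If some
coefficient has a pole, then all but $o(d^n)$ of the $d^n$ branches of fixed
points of $f_t^n$ have a multiplier with a pole of order $(\chi_f+o(1))n$.
For rational functions, compare \cite{FRL25}. We do not determine the entropy
in positive residue characteristic.

\subsection*{Organization of the article}
Section \ref{sec:structure} studies orbit segments with prescribed end
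values, and derives Theorem \ref{th:structure}. In Section
\ref{sec:entropy}, we count escaping critical points to see that $\chi_f>0$,
and deduce Theorem \ref{th:entropy}. Section \ref{sec:periodic} is devoted to
Theorem \ref{th:periodic}.

\section{Proof of Theorem \ref{th:structure}}\label{sec:structure}

\subsection{Background on orbit segments}
Extend $d_i,p_i,a_i$ to $k$-periodic sequences on $\bZ$. Define
$x_i\in A:=K[x,y]$ by $x_1=x$, $x_0=y$, and $x_{i+1}=p_i(x_i)+a_ix_{i-1}$, so
that $x_i\circ f=x_{i+k}$.

Let $r_i$ be the largest absolute value of a root of $p_i$. By the
contraction principle applied to $(\log R_i)_i$, there is a unique
$k$-periodic sequence of numbers $R_i>0$ such that
\begin{gather*}
R_i^{d_i}=\max\{R_{i+1},\ |a_i|R_{i-1},\ r_i^{d_i}\}.
\end{gather*}
The $\log R_i$ solve a diagonally dominant linear system having an integer
matrix and constant terms in $\log|K^*|$, so $R_i\in|K^*|$. Dividing $x_i$ by
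constants of absolute value $R_i$, chosen $k$-periodically, we obtain
$y_i\in A$ satisfying $y_i\circ f=y_{i+k}$ and
\begin{gather}
b_ly_{l+1}+c_ly_{l-1}=q_l(y_l)\quad\text{for every }l\in\bZ.\label{eq:recurrence}
\end{gather}
Here $b_l,c_l\in\cO\setminus\{0\}$, $q_l\in\cO[y]$ is monic of degree $d_l$,
and
\begin{gather}
\max\Bigl\{|b_l|,\ |c_l|,\ \max_{q_l(\zeta)=0}|\zeta|\Bigr\}=1,\qquad
J_f=\prod_{l=1}^k\frac{c_l}{b_l}.\label{eq:normalized}
\end{gather}
From now on, $Df$ is computed in the coordinates $(y_1,y_0)$.

For a finite interval $I=[i,j]$ in $\bZ$, set
\begin{gather*}
D_I:=d_i\cdots d_j,\qquad\pi_I=(u,v):=(y_{i-1},y_{j+1}):\sA^2\to\sA^2.
\end{gather*}
The algebra $A$ is generated by $y_{i-1},\ldots,y_{j+1}$ subject to
\eqref{eq:recurrence} for $l\in I$. The leading monomials $y_l^{d_l}$ of
these equations are pairwise coprime, so $A$ is a free $K[u,v]$-module of
rank $D_I$ with the basis
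\begin{gather}
y^e=\prod_{l\in I}y_l^{e_l},\qquad0\le e_l<d_l.\label{eq:basis}
\end{gather}
The same basis serves over any base ring for any system $q_l(y_l)=\ell_l$,
$l\in I$, in which the $\ell_l$ are affine in $(y_l)_{l\in I}$. Looking at
\eqref{eq:recurrence} for an $l\in I$ maximizing $|y_l|$, we have the {\em
maximum principle}
\begin{gather}
\max_{l\in I}|y_l|^2\le\max\{1,|u|,|v|\}\quad\text{on }\sA^2.\label{eq:maximum}
\end{gather}
Hence
\begin{gather*}
X_I:=\{|u|\le1,|v|\le1\}=\bigcap_{l=i-1}^{j+1}\{|y_l|\le1\},\qquad
f^{-1}(X_I)=X_{I+k},\qquad\sK(f)=\bigcap_IX_I.
\end{gather*}

For $I=[1-nk,nk]$, by \eqref{eq:maximum}, $d^{-n}\log\max\{1,|u|,|v|\}$ tends
to $\max\{g^+,g^-\}$ locally uniformly. The Monge--Amp\`ere operator is
continuous under such limits and commutes with finite pullbacks
(\cite{CLD}). Hence, $\delta_{\can}$ being the Dirac measure at the Gauss
point,
\begin{gather}
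\mu_f=\lim_{n\to\infty}d^{-2n}\,\pi_{[1-nk,nk]}^*\delta_{\can}.\label{eq:mulimit}
\end{gather}
This is the only property of $\mu_f$ used below, and it may be taken as the
definition; the existence of the limit will be reproved.

\subsection{The components of $X_I$}
The affinoid algebra of $X_I$ is $B_I:=A\otimes_{K[u,v]}K\langle u,v\rangle$.
Let $\cW_I$ be the finite set of components of $X_I$. Each $W\in\cW_I$
corresponds to an idempotent $e_W\in B_I$, and we denote by $\deg W\ge1$ the
rank of the projective $K\langle u,v\rangle$-module $e_WB_I$. Then
$\sum_W\deg W=D_I$. These components play the role of the crossed mappings of
Hubbard and Oberste-Vorth \cite{HOV}.

Let $F$ be the completion of $K(u,v)$ for the Gauss norm, let
$K_u,K_v\subset F$ be the closures of $K(u),K(v)$, and let $K'$ be a
completed algebraic closure of $K_u$. Over $K_u$, the function $v$ is a
polynomial $P(s)$ of degree $D_I$ in $s=y_i$. The set
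$\{s\in K':|P(s)|\le1\}$ is a finite disjoint union of closed disks, each
mapped onto the unit disk. We call them the {\em horizontal disks}. Each of
them lies over one $W\in\cW_I$, and the degrees of $P$ on those lying over
$W$ add up to $\deg W$.

\begin{lemma}\label{th:shilov}
Every $W\in\cW_I$ contains exactly one point $\xi_W$ lying over the Gauss
point under $\pi_I$, and $|Q(\xi_W)|=\max_W|Q|$ for every $Q\in A$. The
horizontal disks over $W$ are conjugate over $K_u$, so $P$ has the same
degree $\deg_hW$ on all of them.
\end{lemma}

\begin{proof}
The points over the Gauss point correspond to the local factors of the
finite $F$-algebra $A\otimes_{K[u,v]}F$, and every $W$ contains at least one
of them. Let $e$ be the idempotent of one such point.

The algebra $A\otimes_{K[u,v]}K_u\langle v\rangle$ is that of the domain
$\{|P|\le1\}$ in the line over $K_u$. The components of this domain are the
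images of the Galois orbits of horizontal disks. A horizontal disk has only
one point over the Gauss point of the $v$-line, namely its boundary point, so
the same is true of each component. Hence the coordinates of $e$ in the basis
\eqref{eq:basis} belong to $K_u\langle v\rangle$. By the symmetry of
\eqref{eq:recurrence}, they also belong to $K_v\langle u\rangle$.

Now $K_u$ has an orthonormal basis over $K$ consisting of the $u^n$,
$n\ge0$, and the $(u-a)^{-n}$, $n\ge1$, where $a$ runs over representatives
of $\tilde K$. The same holds for $K_v$, and the products of the two bases
are orthonormal in $F$. Comparing expansions, we get
\begin{gather*}
K_u\langle v\rangle\cap K_v\langle u\rangle=K\langle u,v\rangle.
\end{gather*}
Thus $e\in B_I$, so the chosen point is the only one over the Gauss point in
its component of $X_I$. This also gives the assertion on the horizontal
disks.

Finally, consider the characteristic polynomial of $Q$ on $e_WB_I$. All its
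roots over $F$ have the absolute value $|Q(\xi_W)|$, so its $r$-th
coefficient has Gauss norm $\le|Q(\xi_W)|^r$. Hence $|Q|\le|Q(\xi_W)|$ on
$W$.
\end{proof}

\begin{lemma}\label{th:counting}
Let $I$ be the disjoint union of intervals $I_1,\ldots,I_L$, let
$W^r\in\cW_{I_r}$, and set $Z:=\bigcap_rW^r\subset X_I$. Then
\begin{gather}
\sum_{W\in\cW_I,\ W\subset Z}\deg W=\prod_{r=1}^L\deg W^r.\label{eq:product}
\end{gather}
If $\#I=nk$, then also $d^n\nu_n(Z)=\prod_r\deg W^r$.
\end{lemma}

\begin{proof}
Write $I=[i,j]$ and $I_r=[i_r,j_r]$. In the equations \eqref{eq:recurrence}
for $l\in I$, put $y_{i-1}=y_{j+1}=0$ for the former assertion, and
$y_{i-1}=y_j$, $y_{j+1}=y_i$ for the latter. This defines the finite scheme
$\pi_I^{-1}(0,0)$ or $\Fix(f^n)$, respectively, and we need to compute the
length of its part in $Z$.

Introduce a parameter $t$, and in the equations indexed by $I_r$, replace the
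two end values $y_{i_r-1},y_{j_r+1}$ with $ty_{i_r-1},ty_{j_r+1}$. The new
system defines an algebra $C$ which is free of rank $D_I$ over
$K\langle t\rangle$ and in which the $y_l$ are power-bounded. For each $r$,
there is a homomorphism $B_{I_r}\to C$ sending $y_l$ to $y_l$ for $l\in I_r$
and $(u,v)$ to $(ty_{i_r-1},ty_{j_r+1})$. Let $e$ be the product of the
images of the $e_{W^r}$. The projective $K\langle t\rangle$-module $eC$ has
constant rank. At $t=1$, this rank is the desired length. At $t=0$, the
system is the product of the fibers $\pi_{I_r}^{-1}(0,0)$, so the rank is
$\prod_r\deg W^r$.
\end{proof}

\subsection{A bound of entropy}
The next count adapts the linear independence argument of R\'onyai, Babai,
and Ganapathy \cite{RBG} for zero-patterns, and localizes it by a Schwarz
lemma.

\begin{lemma}\label{th:patterns}
For every $f$-invariant probability measure $\nu$ on $\sK(f)$ and every
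$N\in\bN$,
\begin{gather}
N\,h_\nu(f)\le\sum_{W\in\cW_{[1,Nk]}}\nu(W)\log\frac{\deg W}{\nu(W)}.
\label{eq:entropybound}
\end{gather}
\end{lemma}

\begin{proof}
Fix $Q_1,\ldots,Q_q\in A$, and let $\cP$ be the partition generated by the
sets $\{|Q_a|\le1\}$. Every point of $\sA^2$ has arbitrarily small
neighborhoods which are atoms of such partitions. By the regularity of $\nu$,
it is thus enough to bound $h_\nu(f^N,\cP)$.

For $R\ge1$ in $|K^*|$, set
$B_I^R:=A\otimes_{K[u,v]}K\langle R^{-1}u,R^{-1}v\rangle\subset B_I$. Equip it
with the norm $\|\cdot\|_R$ for which the monomials $u^\alpha v^\beta y^e$
are orthogonal and have the norms $R^{\alpha+\beta+|e|}$. Rewriting a
polynomial by means of \eqref{eq:recurrence} involves only coefficients in
$\cO$ and does not increase the total degree. Hence this norm is
submultiplicative, and $B_I^R\to B_{I'}^R$ does not increase norms for
$I\subset I'$.

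The spectra of the $B_I^R$ are compact and decrease to $X_I$ as
$R\downarrow1$. We can therefore fix $R>1$ such that
$e_W\in B^R_{[1,Nk]}$ for every $W\in\cW:=\cW_{[1,Nk]}$.

Let $L\in\bN$, $W^0,\ldots,W^{L-1}\in\cW$, and
$Z:=\bigcap_rf^{-rN}(W^r)$. The {\em pattern} of $z\in Z$ is
\begin{gather*}
S(z):=\{(a,r):1\le a\le q,\ 0\le r<L,\ |Q_a(f^{rN}(z))|>1\}.
\end{gather*}
We claim that at most $CL^2\prod_r\deg W^r$ patterns occur on $Z$, where $C$
is independent of $L$ and $Z$.

For an occurring pattern $S$, set $G_S:=\prod_{(a,r)\in S}Q_a\circ f^{rN}$.
Consider $G=\sum_S\gamma_SG_S$, where $\gamma_S\in K$ and
$\max_S|\gamma_S|=1$. Choose $S$ maximal for inclusion among those with
$|\gamma_S|=1$, and $z\in Z$ with $S(z)=S$. Then $|G_{S'}(z)|\le|G_S(z)|$
for every $S'$, with equality only if $S'\supset S$. Hence
\begin{gather}
\max_Z|G|\ge|G(z)|=|G_S(z)|\ge1.\label{eq:lower}
\end{gather}

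Set $I=[1,LNk]$, and let $e\in B_I^R$ be the idempotent of $Z$. Then
$\|eG\|_R\le C_1^L$ for a constant $C_1$. Choose an integer $T=O(L)$ such that
$R^T>C_1^L$. By \eqref{eq:product}, $eB_I^R/(u^T,v^T)eB_I^R$ has dimension
$T^2\prod_r\deg W^r$. If there were more patterns than this, then we could
choose $G$ so that $eG\in(u^T,v^T)B_I^R$. This would give
\begin{gather*}
\max_Z|G|\le\|eG\|_1\le R^{-T}\|eG\|_R<1,
\end{gather*}
contradicting \eqref{eq:lower}. The claim follows.

Conditioning on $(W^0,\ldots,W^{L-1})$, we now have
\begin{gather*}
H_\nu\Bigl(\bigvee_{r<L}f^{-rN}\cP\Bigr)
\le L\,H_\nu(\cW)+L\sum_{W\in\cW}\nu(W)\log\deg W+\log(CL^2).
\end{gather*}
It remains to divide by $L$ and let $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:structure}]
A nested intersection of non-empty compact connected sets is non-empty and
connected, so $\Omega=\varprojlim_I\cW_I$. Write $W_I(\omega)$ for the element
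of $\cW_I$ containing $\omega$. By Lemma \ref{th:shilov}, the seminorms
$\xi_{W_I(\omega)}$ decrease as $I$ grows. Their limit $\xi(\omega)$ belongs
to $\omega$ and dominates every point of $\omega$, which characterizes it.
Clearly $f\circ\xi=\xi\circ f$.

By \eqref{eq:product}, there is an $f$-invariant probability measure $\mm$ on
$\Omega$ such that
\begin{gather*}
\mm(W)=\frac{\deg W}{D_I}\quad\text{for every }W\in\cW_I,
\end{gather*}
and {\em the random variables $W_I(\omega)$ attached to disjoint intervals
are independent}. By Lemma \ref{th:shilov},
$D_I^{-1}\pi_I^*\delta_{\can}=\sum_W\mm(W)\delta_{\xi_W}$. The dominated
convergence theorem and \eqref{eq:mulimit} now yield
\eqref{eq:disintegration}, and in particular $\mm$ is the image of $\mu_f$.

For a continuous function $\phi$ on $\sA^2$, let $\phi_I$ be the function
equal to $\phi(\xi_W)$ on each $W\in\cW_I$. By \eqref{eq:disintegration},
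$\phi_I\to\phi$ in $L^1(\mu_f)$. Hence $\sK(f)\to\Omega$ induces an
isomorphism of measure algebras. Each finite partition $\cW_I$ generates a
finitely dependent, hence weak Bernoulli, process under $f$. Such a process is
Bernoulli, and so is an increasing limit of Bernoulli factors (\cite{Orn}).
Thus $(f,\mu_f)$ is Bernoulli.

Finally, the right hand side of \eqref{eq:entropybound} equals
$N\log d-\sum_W\nu(W)\log(\nu(W)/\mm(W))$. The last sum is non-negative, and
vanishes only if $\nu=\mm$ on $\cW_{[1,Nk]}$. This and the invariance of
$\nu$ give the remaining assertion.
\end{proof}

\section{Proof of Theorem \ref{th:entropy}}\label{sec:entropy}
From now on, we assume \eqref{eq:standing}. In residue characteristic $0$,
the following facts are read off from the Taylor expansion of a polynomial
$Q$. If $Q$ has degree $e\ge1$ on an open or closed disk, then it has exactly
$e-1$ critical points there. Moreover, $Q$ maps a closed disk $\Delta$ of
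radius $\rho$ onto a closed disk of radius $\rho\max_\Delta|Q'|$.

\subsection{Derivatives and diameters}
The derivations $\partial_u,\partial_v$ of $K(u,v)$ extend uniquely to its
finite extension $K(x,y)$. For $W\in\cW_I$ and $Q\in A$, set
$\diam_WQ:=\max_W|Q-Q(z)|$, which is independent of the choice of a classical
point $z\in W$.

\begin{lemma}\label{th:diameter}
For every $W\in\cW_I$ and every $Q\in A$,
\begin{gather*}
\diam_WQ=\max\{|\partial_uQ(\xi_W)|,|\partial_vQ(\xi_W)|\},
\end{gather*}
and $Q$ maps each horizontal disk over $W$ onto a disk of radius
$|\partial_vQ(\xi_W)|$.
\end{lemma}

\begin{proof}
A horizontal disk $\Delta$ has radius $1/\max_\Delta|P'|$, its boundary point
lies over $\xi_W$, and $\partial_vQ=Q'(s)/P'(s)$. This gives the latter
assertion.

The completed residue field $E$ of $\xi_W$ is a finite extension of $F$. It
is unramified, since $|F^*|=|K^*|$ is divisible and the residue
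characteristic is $0$. Hence $\partial_u,\partial_v$ extend to operators of
norm $\le1$ on $E$, which induce the partial derivatives on the finite
extension $\tilde E$ of $\tilde K(u,v)$.

Let $Q$ be non-constant, and normalize it so that $Q(z)=0$ and
$\max_W|Q|=1$. For every $c\in\cO$, we have $|(Q-c)(\xi_W)|=\max_W|Q-c|=1$.
So the residue of $Q$ in $\tilde E$ is not in $\tilde K$, and one of its
partial derivatives is non-zero.
\end{proof}

For the one-dimensional version of this relation, see \cite{FRL25}. Set
\begin{gather*}
W_n(\omega):=W_{[1,nk]}(\omega),\qquad
\Lambda_n(\omega):=\log\max_{W_n(\omega)}\|Df^n\|.
\end{gather*}
Both $(\Lambda_n)$ and, by \eqref{eq:product}, $(\log\deg W_n)$ are
subadditive over the ergodic system $(\Omega,f,\mm)$. By Kingman's theorem,
there are constants $\chi$ and $\theta\ge0$ such that
\begin{gather}
\frac{\Lambda_n}n\to\chi\quad\text{and}\quad\frac{\log\deg W_n}n\to\theta
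\quad\text{in }L^1(\mm).\label{eq:kingman}
\end{gather}
Here $\chi=\chi_f$. Indeed, $\chi\ge\chi_f$ is clear. Conversely,
\begin{gather*}
\Lambda_{LN}\le\sum_{r<L}\max_{W_{LN}}\log\|Df^N\circ f^{rN}\|.
\end{gather*}
For fixed $N$, the terms are uniformly bounded, and the mean of the $r$-th
one tends to $\int\log\|Df^N\|\rd\mu_f$ as $\min\{r,L-r\}\to\infty$. Hence
$N\chi\le\int\log\|Df^N\|\rd\mu_f$ for every $N$.

\begin{lemma}\label{th:cocycle}
Let $(u,v)=(y_0,y_{nk+1})$, and set $z_l:=(y_{lk+1},y_{lk})$ for $0<l<n$. At
the point $\xi_{W_n(\omega)}$, we have $\log|P'|=\Lambda_n(\omega)\ge0$ and
\begin{gather}
-\Lambda_{n-l}(f^l\omega)\le\log\|\partial_vz_l\|
\le\Lambda_l(\omega)-\Lambda_n(\omega),\qquad
\log\|\partial_uz_l\|\le\Lambda_{n-l}(f^l\omega)-\Lambda_n(\omega).
\label{eq:middle}
\end{gather}
\end{lemma}

\begin{proof}
Write $Df^n=\bigl(\begin{smallmatrix}\alpha&\beta\\
\gamma&\eta\end{smallmatrix}\bigr)$, so that $\alpha=P'$. Defining $z_0,z_n$
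in the same way, we have
\begin{gather*}
\partial_vz_0=(1/\alpha,0),\quad\partial_uz_0=(-\beta/\alpha,1),\quad
\partial_vz_n=(1,\gamma/\alpha),\quad\partial_uz_n=(0,J_f^n/\alpha).
\end{gather*}
By Lemma \ref{th:diameter}, these vectors have norms $\le1$ at
$\xi_{W_n(\omega)}$. So $1,|\beta|,|\gamma|\le|\alpha|$ there, and then
$|\eta|=|J_f^n+\beta\gamma|/|\alpha|\le|\alpha|$. With Lemma
\ref{th:shilov}, this gives the first assertion.

For either derivation $\partial$, we have $\partial z_l=Df^l\cdot\partial z_0$
and $\partial z_n=(Df^{n-l}\circ f^l)\cdot\partial z_l$. Since
$\|M^{-1}\|=\|M\|/|\det M|$ for a $2\times2$ matrix $M$ and $|J_f|\le1$, we
obtain \eqref{eq:middle}.
\end{proof}

\subsection{Escaping critical points}
Assume in this subsection that $f$ is not integral. Then $|b_l|<1$ for some
$l$; otherwise $R_{l+1}=R_l^{d_l}$ for every $l$, so $R_l\equiv1$ and $f$ is
integral. By \eqref{eq:normalized} and $|J_f|\le1$, also $|c_l|<1$ for some
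$l$. Choose $i\le j$ such that
\begin{gather*}
|c_i|<1,\qquad\tau:=-\log|b_j|>0,
\end{gather*}
and $j-i$ is minimal. Then $j-i<k$, and $b_i,\ldots,b_{j-1}$ and
$c_{i+1},\ldots,c_j$ are units. By \eqref{eq:recurrence}, $y_j$ and
$b_jy_{j+1}$ belong to $\cO[y_{i-1},y_i]$, and their reductions are
polynomials $g_0(y_i)$ and $g_1(y_i)$ in $y_i$ only. Setting
$e:=d_i\cdots d_j$, we have $\deg g_1=e$ and $\deg g_0=e/d_j$.

\begin{lemma}\label{th:tworoots}
The polynomial $g_1$ has at least two distinct roots in $\tilde K$.
\end{lemma}

\begin{proof}
If $i=j$, then $g_1$ is the reduction of $q_i$. It has a non-zero root by
\eqref{eq:normalized}, and its roots add up to $0$, so we are done.

Let $i<j$. Running the reduced recurrence backwards, we see that
$s\in\tilde K[g_0(s),g_1(s)]$, so $s\mapsto(g_0(s),g_1(s))$ is an injective
immersion. Suppose that $g_1$ has only one root. After a translation, $g_1$
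is a multiple of $s^e$, and then $g_0'(0)\ne0$. For a primitive $e$-th root
of unity $\zeta$, the polynomial $g_0(\zeta s)-g_0(s)$ vanishes only at $0$,
and to order one. But its degree is $e/d_j\ge2$, a contradiction.
\end{proof}

The next lemma relates the exponent to escaping critical points, in the
spirit of the formula of Bedford and Smillie \cite{BS5}. Over $\bC$, that
formula was used in \cite{CD} to estimate the exponent when the $a_i$ are
fixed.

\begin{lemma}\label{th:positive}
For every $n\ge2$,
\begin{gather*}
\int\Lambda_n\,\rd\mm\ge(n-1)\frac{(d-1)\tau}{d^2}\quad\text{and}\quad
\mm\bigl(\{\deg_hW_n\le2d^2\}\bigr)\ge\frac1{2d^2}.
\end{gather*}
In particular, $\chi_f>0$.
\end{lemma}

\begin{proof}
Take $I=[1,nk]$, and regard each $y_l$, $l\ge1$, as a polynomial over $K'$ in
$s=y_1$. Its degree is $D_l:=d_1\cdots d_{l-1}$. The polynomial $P=y_{nk+1}$
has degree $D:=d^n$, and its leading coefficient $\kappa$ satisfies
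$|\kappa|\ge1$.

Choose $w\in K'$ with $|w|=1$ whose residue class contains no critical value
of $P$. Then at each root of $P=w$, $|P'|$ equals its maximum on the
horizontal disk containing that root. Moreover,
\begin{gather*}
\prod_{P(s)=w}P'(s)=\pm\kappa D^D\prod_{P'(c)=0}(P(c)-w).
\end{gather*}
For $t\ge0$, let $N(t)$ be the number of critical points $c$ of $P$, with
multiplicities, such that $\log|P(c)|>t$. By Lemma \ref{th:cocycle} and
$|D|=1$,
\begin{gather}
\int\Lambda_n\,\rd\mm=\frac1D\sum_{P(s)=w}\log|P'(s)|
\ge\frac1D\int_0^\infty N(t)\,\rd t.\label{eq:critical}
\end{gather}
If $t\in\log|K^*|$, then counting the critical points in each disk, we see
that $\{\log|P|\le t\}$ consists of exactly $N(t)+1$ disks.

Let $[i,j]$ be any translate by a multiple of $k$ of the interval chosen
above which is contained in $[1,nk]$. We claim that
\begin{gather}
N(t)\ge D_i\quad\text{for }0\le t<\frac{\tau D}{d\,D_i}.\label{eq:manydisks}
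\end{gather}
Take two roots of $g_1$ by Lemma \ref{th:tworoots}. The preimage under $y_i$
of the two corresponding open residue disks is a disjoint union of open disks
$V$. Their degrees add up to $2D_i$, and $y_i$ has only $D_i-1$ critical
points, so there are at least $D_i+1$ of them.

Fix such a $V$, with $y_i(V)=\{|y-a|<1\}$, and let $m\ge1$ be the
multiplicity of the residue of $a$ as a root of $g_1$. On $V$, we have
$|y_{i-1}|\le1$ by \eqref{eq:maximum}, and hence $|y_j|\le1$. Let
$\|\cdot\|_\rho$ be the maximum norms on concentric closed disks exhausting
$V$. They are multiplicative, and $\|y_i-a\|_\rho$ increases strictly to $1$.
So for $\rho$ close to the radius of $V$,
\begin{gather*}
\|y_{j+1}\|_\rho=e^\tau\|y_i-a\|_\rho^m>1\ge\|y_j\|_\rho.
\end{gather*}
By \eqref{eq:recurrence} and induction,
$\|y_{l+1}\|_\rho=\|y_l\|_\rho^{d_l}/|b_l|$ for every $l>j$. Hence
$\|P\|_\rho$ is strictly increasing there, so $P$ has a zero in $V$, and
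\begin{gather*}
\sup_V\log|P|\ge\frac{\tau D}{D_{j+1}}\ge\frac{\tau D}{d\,D_i}.
\end{gather*}
For $t\in\log|K^*|$ in the range \eqref{eq:manydisks}, the disk of
$\{\log|P|\le t\}$ containing this zero cannot contain $V$, so it is
contained in $V$. Thus there are at least $D_i+1$ such disks. As $N$ is
monotone, \eqref{eq:manydisks} follows.

The claim applies to $i=i_0,i_0+k,\ldots,i_0+(n-2)k$ for some $i_0\in[1,k]$,
and $D_{i+k}=dD_i$. The intervals
$\bigl(\tau D/(d^2D_i),\tau D/(dD_i)\bigr)$ are disjoint, and each
contributes at least $(d-1)\tau/d^2$ to \eqref{eq:critical}. This proves the
first inequality.

The last value of $i$ shows that there are more than $D/d^2$ horizontal
disks. Fewer than $D/(2d^2)$ of them have degree $>2d^2$, and each of the
others contributes at least $1/D$ to $\mm(\{\deg_hW_n\le2d^2\})$. This proves
the second inequality.
\end{proof}

\subsection{Proof of Theorem \ref{th:entropy}}

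\subsection*{(I)} Suppose that $f$ is not integral. Let $\rho_N(\omega)$ be
the larger of the diameters of $y_0$ and $y_1$ on $W_{[1-Nk,Nk]}(\omega)$.
Apply Lemma \ref{th:diameter} and \eqref{eq:middle} with $(n,l)=(2N,N)$ to
$f^{-N}\omega$. By \eqref{eq:kingman} and $\chi_f>0$, we have
\begin{gather}
\lim_{N\to\infty}\mm\bigl(\{\rho_N\le e^{-\chi_fN/2}\}\bigr)=1.\label{eq:shrinking}
\end{gather}
Since $\rho_N$ is non-increasing, it tends to $0$ almost everywhere. As $K$
is complete, almost every $\omega$ is a single classical point. By
compactness, for every continuous function $\phi$ on $\sA^2$, we then have
\begin{gather}
\lim_{I\uparrow\bZ}\sum_{W\in\cW_I}\mm(W)\Bigl(\max_W\phi-\min_W\phi\Bigr)=0.
\label{eq:oscillation}
\end{gather}

Let us next see that $\theta=0$. By \eqref{eq:middle} with $(n,l)=(3N,2N)$
and \eqref{eq:kingman}, at $\xi_W$ for $W=W_{3N}(\omega)$, we have
\begin{gather*}
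\|\partial_uz_{2N}\|<e^{-3\chi_fN/2}<\|\partial_vz_{2N}\|
\end{gather*}
with probability tending to $1$. When this holds, Lemma \ref{th:diameter}
gives $r\in\{2Nk,2Nk+1\}$ such that
$\diam_Wy_r=|\partial_vy_r(\xi_W)|=:\rho$. Let $a\in K$ be a value of $y_r$
on $W$. Then $y_r$ maps every horizontal disk over $W$ onto a disk of radius
$\rho$ contained in $\{|y-a|\le\rho\}$, so onto $\{|y-a|\le\rho\}$ itself.

Hence each of these horizontal disks contains a $K'$-point of the fiber
$\pi_{[1,r-1]}^{-1}(u,a)$, and this point lies over $W_{[1,r-1]}(\omega)$.
The number of the horizontal disks over $W$ is therefore at most
$\deg W_{[1,r-1]}(\omega)$, which is at most $d\cdot\deg W_{2N-1}(\omega)$ by
\eqref{eq:product}. Together with Lemma \ref{th:positive}, this shows that
\begin{gather*}
\deg W_{3N}\le2d^3\deg W_{2N-1}
\end{gather*}
with probability at least $1/(2d^2)-o(1)$. By \eqref{eq:kingman},
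$3\theta\le2\theta$, that is, $\theta=0$.

The partition $\cW_{[1,nk]}$ generates an independent process under $f^n$, so
\begin{gather*}
h_{\mu_f}(f)\ge\frac1nH_{\mm}(\cW_{[1,nk]})
=\log d-\frac1n\int\log\deg W_n\,\rd\mm\to\log d\quad\text{as }n\to\infty.
\end{gather*}
By Theorem \ref{th:structure} and the variational principle on compact
Hausdorff spaces (\cite{Goo}), $h_{\mathrm{top}}(f)=h_{\mu_f}(f)=\log d$. If
$h_\nu(f)=\log d$, then $\nu=\mm$ on every $\cW_I$ by Theorem
\ref{th:structure}, and so $\nu=\mu_f$ by \eqref{eq:oscillation}.

\subsection*{(II)} Suppose that $f$ is integral. Then $R_l\equiv1$, and we
take $y_l=x_l$. Each $X_{[i,j]}$ is the bidisk $\{|y_{i-1}|\le1,|y_i|\le1\}$,
so $\Omega$ is a singleton and $\mu_f=\delta_\xi$ for
$\xi:=\lim_I\xi_{X_I}$. For $i\le0$, $y_0\in\cO[y_{i-1},y_i]$ is monic and
non-constant in $y_i$. Hence $|(y_0-a)(\xi)|=1$ for every $a\in\cO$, and
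$\xi$ is not classical. Since $\|Df^n\|\le1$ on $X_{[1,nk]}$, there are no
saddles, and $\chi_f=0$ by Lemma \ref{th:cocycle}.

For the entropy, we use a variant of the $\epsilon$-reduction in \cite{FTX}.
Let $\nu$ be an invariant probability measure, and let $\cP$ be generated by
$\{|Q_a|\le1\}$, $1\le a\le q$, as in the proof of Lemma \ref{th:patterns}.
Choose $c\in\cO\setminus\{0\}$ and a finitely generated subring
$\cO_0\subset\cO$ containing the coefficients of $f$ and of the $cQ_a$. For
$z\in\sK(f)$,
\begin{gather*}
\mathfrak a(z):=\{G\in\cO_0[x,y]:|G(z)|\le|c|\}
\end{gather*}
is an ideal, which determines the atom of $\cP$ containing $f^n(z)$ for every
$n\ge0$. A countable Noetherian ring has only countably many ideals. So for
every $\epsilon>0$, finitely many of them, say $M$, account for a set of
measure $\ge1-\epsilon$, and
\begin{gather*}
H_\nu\Bigl(\bigvee_{r<n}f^{-r}\cP\Bigr)\le\log(M+1)+\epsilon n\log\#\cP.
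\end{gather*}
Hence $h_\nu(f)=0$, and $h_{\mathrm{top}}(f)=0$ by the variational
principle. \qed

\section{Proof of Theorem \ref{th:periodic}}\label{sec:periodic}

\subsection{The non-integral case}
By Lemma \ref{th:counting},
\begin{gather}
\nu_n(W)=\mm(W)\quad\text{for every }W\in\cW_I\text{ whenever }\#I\le nk.
\label{eq:exact}
\end{gather}
With \eqref{eq:oscillation}, this proves \eqref{eq:equidist}.

Let us turn to the multipliers, and set $N:=\lfloor n/2\rfloor$. By
\eqref{eq:recurrence}, there is $C>1$ such that
$\|Df^\ell(z)-Df^\ell(z')\|\le C^\ell\|z-z'\|$ for any classical
$z,z'\in X_{[1-Nk,Nk]}$ and any $\ell\le N$. Fix an integer $L\ge8$ such that
$3\log C/L<\chi_f/5$. Let $\ell=\ell(n)\to\infty$ satisfy $\ell\le3n/L$.

By \eqref{eq:shrinking}, with probability tending to $1$, $Df^\ell$ varies by
less than $1$ on the classical points of $W_{[1-Nk,Nk]}(\omega)$. By
Kingman's theorem, $\ell^{-1}\log\|Df^\ell(\xi(\omega))\|\to\chi_f>0$ almost
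everywhere, and $\xi(\omega)$ is almost surely classical. Hence by
\eqref{eq:exact},
\begin{gather}
\log\|Df^\ell(z)\|=\chi_f\ell+o(n)\label{eq:typical}
\end{gather}
for every $z$ outside a set of $\nu_n$-measure $o(1)$.

Write $n=n_1+\cdots+n_L$ with $|n_r-n/L|<1$, and factor
$Df^n(z)=M_L\cdots M_1$ accordingly, the indices being taken modulo $L$.
Since $\nu_n$ is $f$-invariant, \eqref{eq:typical} shows that outside a set
of $\nu_n$-measure $o(1)$,
\begin{gather*}
\log\|M_r\|=\chi_fn_r+o(n)\quad\text{and}\quad
\log\|M_{r+1}M_r\|=\chi_f(n_r+n_{r+1})+o(n)\quad\text{for every }r.
\end{gather*}

We conclude by an ultrametric form of the avalanche principle of Goldstein
and Schlag \cite{GS}. Changing the entry of $M_r$ opposite to a largest one,
we write
\begin{gather*}
M_r=\sigma_r(\alpha_r\beta_r^{\mathsf T}+E_r),\qquad|\sigma_r|=\|M_r\|,\qquad
\|E_r\|=\frac{|\det M_r|}{\|M_r\|^2}\le e^{-\chi_fn/L},
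\end{gather*}
where $\alpha_r,\beta_r$ are column vectors of norm $1$ and $n$ is large. The
estimate of $\|M_{r+1}M_r\|$ gives
$|\beta_{r+1}^{\mathsf T}\alpha_r|=e^{o(n)}$. Now
$\tr(M_L\cdots M_1)/\prod_r\sigma_r$ differs from
$\prod_r\beta_{r+1}^{\mathsf T}\alpha_r$ by at most $e^{-\chi_fn/L}$. Hence
\begin{gather*}
\log|\tr Df^n(z)|=\chi_fn+o(n).
\end{gather*}
Since $|\det Df^n|\le1$, the point $z$ is a saddle and
$|\lambda^u(z)|=|\tr Df^n(z)|$.

\subsection{The integral case}
We need to see that $\nu_n\to\delta_\xi$. The equations in the proof of Lemma
\ref{th:counting} define a finite free model of $\Fix(f^n)$ over $\cO$. So
the number of fixed points of $f^n$ in a residue class equals the
corresponding multiplicity in the reduced system.

Suppose first that $|J_f|=1$. Then $\xi$ is the Gauss point, and the
reduction $\tilde f$ is a H\'enon-type automorphism over $\tilde K$. Let
$Q\in\cO[x,y]$ have a non-zero reduction $\tilde Q$, and embed a finitely
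generated field of definition of $\tilde f$ and $\tilde Q$ in $\bC$. By
\cite{BLS2}, the fixed points of $\tilde f^n$ equidistribute towards the
complex equilibrium measure, which gives no mass to algebraic curves. So only
$o(d^n)$ of them, with multiplicities, lie on $\{\tilde Q=0\}$. Hence
$\nu_n(\{|Q|=1\})\to1$ for every such $Q$, which means that
$\nu_n\to\delta_\xi$.

Suppose next that $|J_f|<1$. Relabelling the indices cyclically, we assume
that $|a_1|<1$. Then $y_{k+1}$ reduces to a polynomial $g(y_1)$ of degree $d$
over $\tilde K$, and the reduced system is $g^n(y_1)=y_1$. In characteristic
$0$, the multiplicity of a given point as a root of this equation is bounded
in $n$. So any cluster point $\nu$ of $(\nu_n)$ vanishes on each open set
$\{|y_1-a|<1\}$, $a\in\cO$, and by regularity on their union. Since $\nu$ is
invariant, for $\nu$-almost every $z\in\sK(f)$, all the $y_{1+rk}(z)$,
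$r\in\bZ$, have residues transcendental over $\tilde K$. It remains to see
that such a point $z$ equals $\xi$.

Let $\eta_l:=y_l(z)$, an element of the completed residue field $H$ of $z$.
Take a complete extension of $H$ containing a unit $u$ whose residue is
transcendental over $\tilde H$. Fix $N$, and set $I=[i,j]=[1-Nk,Nk]$. For
$l=i+rk$ with $0\le r<2N$, we can write
\begin{gather*}
y_{j+1}=P_r(a_1y_{l-1},y_l),\qquad P_r\in\cO[w,s],\qquad
\tilde P_r(0,s)=g^{2N-r}(s).
\end{gather*}
By the transcendence of the residue of $\eta_l$, $\partial_sP_r$ is a unit on
the residue class of $(0,\eta_l)$. Hensel's lemma for $P_0$ then gives a
solution $(\eta'_l)$ of \eqref{eq:recurrence} such that $\eta'_{i-1}=u$,
$\eta'_{j+1}=\eta_{j+1}$, and $|\eta'_l-\eta_l|<1$ for every $l\ge i$. The
residues of $u$ and $\eta_{j+1}$ are algebraically independent over
$\tilde K$, so this solution defines the point $\xi_{X_I}$ of $\sA^2$.

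For $l=i+rk$, the equality
$P_r(a_1\eta'_{l-1},\eta'_l)=P_r(a_1\eta_{l-1},\eta_l)$ yields
$|\eta'_l-\eta_l|\le|a_1||\eta'_{l-1}-\eta_{l-1}|$. All the later differences
obey the same bound, since the later $y$'s belong to $\cO[a_1y_{l-1},y_l]$.
By induction on $r$,
\begin{gather*}
\max\{|\eta'_0-\eta_0|,|\eta'_1-\eta_1|\}\le|a_1|^N.
\end{gather*}
Letting $N\to\infty$, we obtain $z=\lim_I\xi_{X_I}=\xi$. Hence
$\nu=\delta_\xi$, which finishes the proof of Theorem \ref{th:periodic}. \qed

\end{document}
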